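\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
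\newcommand{\fo}{\mathfrak{o}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{definition}[theorem]{Definition}

\title{Skein algebras of closed surfaces are simple in every Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every simple and simply connected group $G$, the generic skein algebra of a closed surface of genus at least two, which is also the quantum moduli algebra of lattice gauge field theory, is a central simple algebra without zero divisors. In particular all its non-zero representations are faithful.
\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\textbf{Skein algebras of closed surfaces and lattice gauge field theory}}

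Let $G$ be a simple, simply connected algebraic group with Lie algebra $\fg$, and let $\Sigma$ be a closed connected oriented surface of genus $g\geq 2$, without punctures. The \textit{skein algebra} $\cS$ is the vector space over $\bK:=\mathbb{Q}(v)$ spanned by the ribbon graphs in $\Sigma\times[0,1]$ coloured by finite dimensional $U_q\fg$-modules, modulo the local relations given by the Reshetikhin-Turaev functor. Here $q$ is a fixed power of $v$, and the product is given by stacking. This algebra quantizes the character variety $\cX$ of $\Sigma$. For $G=\SL_2$ it is the Kauffman-bracket skein algebra.

\vspace{2mm}
\par Lattice gauge field theory provides a second description. Alekseev-Grosse-Schomerus \cite{AGS} and Buffenoir-Roche \cite{BR} attached to a ciliated graph a \textit{quantum moduli algebra}, defined by finitely many generators and exchange relations. For $G=\SL_2$, Korinman \cite{Kor} proved that these algebras are the stated skein algebras, that they have Poincar\'e-Birkhoff-Witt bases, and that their gauge invariant parts are the skein algebras of punctured surfaces. The comparison with skein algebras holds for every $G$ when $q$ is generic \cite{BBJ1, Coo, GuJS, BFR}. To fill a puncture, one imposes a flatness constraint. This step destroys the explicit bases, and in higher rank little is known about the result. Baseilhac, Faitg and Roche \cite{BFR} showed that $\cS$ is Noetherian and finitely generated, but their proof that there are no zero divisors needs a puncture.

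\vspace{2mm}
\par The algebra of a punctured surface has many quotients, and $\cS$ is one of them. Our purpose is to show that, once the surface is closed, no further relation can be added.

\begin{theorem}\label{theorem1}
The algebra $\cS$ is simple, it has no zero divisors and its center is $\bK$. For every field extension $\bK\subset\bK'$, the algebra $\cS\otimes_{\bK}\bK'$ is again a simple domain, with center $\bK'$. This applies in particular to the complex skein algebra at any transcendental value of $q$.
\end{theorem}

The classical statement is false. The variety $\cX$ is singular and its strata, such as the loci of reducible representations, define many Poisson ideals. Theorem \ref{theorem1} says that none of them can be quantized. It is a multiplicative analogue, for several copies of the adjoint representation, of the conjecture of Levasseur and Stafford \cite{LS} that rings of differential operators on invariant rings of reductive groups are simple.

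\begin{corollary}\label{coro1}
Every non-zero $\cS$-module is faithful and infinite dimensional. In particular, $\cS$ acts faithfully on the skein module of any oriented $3$-manifold having $\Sigma$ as a boundary component, provided that this module is not zero. This is the case for a handlebody.
\end{corollary}

\begin{corollary}\label{coro2}
Let $V_\ell$ be the Reshetikhin-Turaev space of $\Sigma$ for the group $G$ at level $\ell$. Every non-zero element of $\cS$ acts on $V_\ell$ by a non-zero operator when $\ell$ is large enough. Every non-central mapping class of $\Sigma$ acts non-trivially on $\mathbb{P}(V_\ell)$ when $\ell$ is large enough.
\end{corollary}

Let us sketch the proof of Theorem \ref{theorem1}. Consider the skeins with one endpoint on $\Sigma\times\{1\}$, coloured by an irreducible module $V$. Dragging this endpoint around $\Sigma$ defines operators which commute with $\cS$ and satisfy
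\begin{equation}\label{eq_euler}
\prod_{i=1}^g[\mathsf{A}_i,\mathsf{B}_i]=\theta_V^{\pm(2g-2)},
\end{equation}
where $\theta_V$ is the twist of $V$. On a non-zero finite dimensional space, taking determinants would force $\theta_V$ to be a root of unity. Over a noncommutative quotient of $\cS$, the determinant is no longer multiplicative. We compute its defect to first order in $v-1$ and find that it only depends on the stratum of $\cX$ which supports the quotient. When $V$ is the adjoint module, an inequality between Casimir operators shows that the defect can match the right-hand side of \eqref{eq_euler} only on the open stratum.

This argument does not see the ideals which become the unit ideal at $v=1$. We exclude them by specializing $v$ to a root of unity $\zeta$ of large prime order $p$, where a quotient has a support in $\cX$ again, and by using that $\zeta$ is congruent to $1$ modulo the prime above $p$. Earlier results, and the sources of the ideas we borrow, are discussed in Section \ref{sec_comparison}.

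\section{Quantum moduli algebras of closed surfaces}

\subsection{Definitions and first properties}\label{sec_def}

\begin{notations}
Fix $D\geq 1$ such that $D(\lambda,\lambda')\in\mathbb{Z}$ for all weights $\lambda,\lambda'$, and set $q:=v^D$. We write
$$\bA:=\mathbb{Z}[v^{\pm1}],\qquad h:=v-1,\qquad \bO:=\mathbb{Q}[v]_{(h)},$$
and denote extensions of scalars by subscripts. Let $U$ be Lusztig's integral form of $U_q\fg$ and $\mathcal{O}_q[G]$ the dual Hopf algebra over $\bA$. All modules are of type $1$. Over $\bO$, a torsion-free locally finite $U$-module is the direct sum of its isotypic components, and these commute with reduction modulo $h$.

Let $\pi:=\pi_1(\Sigma)$, with standard generators $a_1,b_1,\ldots,a_g,b_g$. Let $\cR\subset G^{2g}$ be the fiber over $1$ of the map $\mu_0:=\prod_i[a_i,b_i]$, and let $\cX:=\operatorname{Spec}\mathbb{Q}[\cR]^G$. We denote by $\beta$ the Killing form of $\fg$.
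\end{notations}

By a theorem of Li \cite{Li}, $\cR$ is geometrically irreducible. The map $\mu_0$ is a submersion at the representations with Zariski dense image. So $\cR$ is a generically smooth local complete intersection, hence it is reduced. It follows that $\cX$ is a geometrically integral variety of dimension $(2g-2)\dim G$.

\vspace{2mm}
\par Let $\cL$ be the quantum moduli algebra of the daisy graph formed by the loops $a_i,b_i$. As an $\bA$-module it is $\mathcal{O}_q[G]^{\otimes 2g}$. Its product is the product of $\mathcal{O}_q[G]^{\otimes 2g}$ precomposed with a product of $R$-matrices, which act through the left and right coregular actions. Gauge transformations make $\cL$ a $U$-module algebra, and we write $\cL^{inv}$ for the invariant subalgebra. We will use the following five known properties.

\vspace{2mm}
\par \textbf{(P1) The Peter-Weyl filtration} (\cite[Chapters 27 and 29]{Lus93}, \cite{Par}, \cite{Jan}).
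Filtering the matrix coefficients by the value on $2\varrho^\vee$ of their highest weight gives an exhaustive algebra filtration $(F_n\cL)_{n\geq 0}$ by $U$-submodules, whose successive quotients are free of finite rank over $\bA$. One has $\cL/h\cL=\mathbb{Z}[G^{2g}]$, and the Rees ring of $\cL/h\cL$ is finitely generated. Each $F_n\cL$ has a good filtration. Hence the invariants of $\cL$ at a root of unity $\zeta$ are spanned over $\mathbb{Q}(\zeta)$ by the specializations of the elements of $\cL^{inv}$.

\vspace{2mm}
\par \textbf{(P2) The classical limit} (\cite{FR, Gol, BBJ1}).
The bracket $\{x,y\}:=(xy-yx)/h \bmod h$ on $\mathbb{Q}[G^{2g}]$ is a non-zero multiple of the Fock-Rosly bracket. It is non-degenerate at the points of $G^{2g}$ whose coordinates are central. On $\cX$ it induces Goldman's bracket. More precisely, for $\rho\in\cR$, let $\omega$ be the symplectic form on $H^1(\pi,\fg_\rho)$ defined by $\beta$ and the cup product. The differential at $\rho$ of a function on $\cX$ is a linear form on $H^1(\pi,\fg_\rho)$, and there is a constant $e\neq 0$, independent of $\rho$, such that
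\begin{equation}\label{eq_goldman}
\{f,f'\}(\rho)=e\,\omega^{-1}(df,df').
\end{equation}

\par \textbf{(P3) Closing the surface} (\cite{BBJ2, Coo, GuJS, BFR}).
Let $\cL_{0,1}$ be the algebra of a single loop, with counit $\epsilon$. The boundary holonomy defines an equivariant algebra morphism $\mu:\cL_{0,1}\to\cL$. Its image commutes with $\cL^{inv}$, and it specializes to $\mu_0^*$ at $v=1$. Set
$$\cN:=\cL/\cL\,\mu(\ker\epsilon).$$
Then $\cS=(\cN_\bK)^U$ is a quotient algebra of $\cL^{inv}_\bK$, and it acts on $\cN_\bK$ on the right. More generally, the right $\cS$-module $(V\otimes\cN_\bK)^U$ is the skein module of $\Sigma\times[0,1]$ with one framed endpoint on the top, coloured by $V$.

\vspace{2mm}
\par \textbf{(P4) Dragging the endpoint.}
By (P3), the fundamental group of the unit tangent bundle of $\Sigma$ acts on $(V\otimes\cN_\bK)^U$ by $\cS$-linear automorphisms. Let $V$ be irreducible with highest weight $\lambda$. The fiber then acts by $\theta_V=q^{\pm(\lambda,\lambda+2\varrho)}$, so lifts $\mathsf{A}_i,\mathsf{B}_i$ of $a_i,b_i$ satisfy Equation \eqref{eq_euler}. These operators and their inverses are given by the holonomy matrices of $\cL$ and by $R$-matrices, so they are defined over $\bO$. Modulo $h$, an element of $(V\otimes \cN_\bO)^U$ is an equivariant map $\varphi:\cR\to V$, and $\gamma\in\pi$ acts by $(\gamma\varphi)(\rho)=\rho(\gamma)\varphi(\rho)$.

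\vspace{2mm}
\par \textbf{(P5) The quantum Frobenius} (\cite{Lus90, DCL, GaJS}).
Let $p>3$ be a prime not dividing $D$. Specialize $v$ to a primitive $p$-th root of unity $\zeta$, and write $\fo:=\mathbb{Z}[\zeta]_{(1-\zeta)}$. Lusztig's Frobenius morphism gives an embedding $\Fr$ of $\fo[G^{2g}]$ onto a central subalgebra $\cZ$ of $\cL_\fo$, with the following properties.
\begin{itemize}
\item[(a)] The algebra $U$ acts on $\cZ$ through the conjugation action of $G$. The map $\Fr$ sends $F_n$ into $F_{pn}$, and modulo $1-\zeta$ it is the $p$-th power map of $\mathbb{F}_p[G^{2g}]$.
\item[(b)] Together with the analogous embedding for $\cL_{0,1}$, it satisfies $\mu\circ\Fr=\Fr\circ\mu_0^*$, and $\epsilon\circ\Fr$ is the evaluation at $1$.
\item[(c)] Let $\Phi_p$ be the cyclotomic polynomial. The bracket on $\cZ\otimes\mathbb{Q}$ obtained by lifting two elements and dividing their commutator by $\Phi_p(v)$ is a non-zero multiple of the Fock-Rosly bracket.
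\end{itemize}
Centrality, (b) and (c) come from two facts about the $R$-matrix. It acts trivially as soon as one of its two arguments is a Frobenius pull-back. On two such arguments, its first order term at $\zeta$ is $p^2$ times its first order term at $1$.

\subsection{Flatness and finiteness}

Write $\cS_\bO:=(\cN_\bO)^U$. It is a quotient of $\cL^{inv}_\bO$.

\begin{lemma}\label{lemma_flat}
The $\bO$-module $\cN_\bO$ is torsion-free and $\cN_\bO/h=\mathbb{Q}[\cR]$. Therefore $\cS_\bO$ is a subring of $\cS$, with $\cS_\bO[h^{-1}]=\cS$ and $\cS_\bO/h=\mathbb{Q}[\cX]$.
\end{lemma}

\begin{proof}
Take a free resolution of $\bO$ as a module over $(\cL_{0,1})_\bO$, and tensor it with $\cL_\bO$. We get a complex $C$ of flat $\bO$-modules with $H_0(C)=\cN_\bO$. The complex $C/h$ computes $\operatorname{Tor}^{\mathbb{Q}[G]}_*(\mathbb{Q}[G^{2g}],\mathbb{Q})$. Since $\cR$ has the expected dimension, $H_0(C/h)=\mathbb{Q}[\cR]$ and $H_1(C/h)=0$. The latter group surjects onto the kernel of $h$ on $H_0(C)$.
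\end{proof}

\begin{lemma}\label{lemma_noeth}
\begin{enumerate}
\item The algebra $\cS_\bO$ is left and right Noetherian.
\item Let $\cJ$ be a left ideal of $\cL$. For all but finitely many primes $p$, the localization of $\cL/\cJ$ at $(\Phi_p)$ is a free $\bA_{(\Phi_p)}$-module.
\item In the setting of {\rm(P5)}, $\cL_\fo$ is a finitely generated $\cZ$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bA'$ be the localization of $\bA$ at the elements $f$ such that $f(1)=1$, so that $h$ lies in the Jacobson radical of $\bA'$. Let $\widetilde{\cL}:=\bigoplus_n F_n\cL_{\bA'}\,t^n$ be the Rees algebra. We claim that each graded left (or right) ideal $I$ of $\widetilde{\cL}$ is finitely generated. By (P1), the graded ring $(\widetilde{\cL}/h)[h]$ of the $h$-adic filtration is a finitely generated commutative ring. So we can choose finitely many homogeneous elements of $I$ whose leading terms generate the ideal of leading terms of $I$. The ideal $I'$ that they generate satisfies $I_n\subset I'_n+h^r\widetilde{\cL}_n$ for all $n$ and $r$. Since $\widetilde{\cL}_n$ is a finite $\bA'$-module, Krull's intersection theorem gives $I_n=I'_n$.

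\vspace{2mm}
\par $(1)$ By the claim $\cL_{\bA'}$ is Noetherian, and so is its localization $\cL_\bO$. The projection onto the invariants is a morphism of $\cL^{inv}_\bO$-bimodules. Hence $\cL^{inv}_\bO$ and its quotient $\cS_\bO$ are Noetherian.

\vspace{2mm}
\par $(2)$ The graded module $\gr(\cL/\cJ)_{\bA'}$ is cyclic over $\widetilde{\cL}$. By the claim its $\bA'$-torsion submodule is finitely generated, so it is killed by some $f\neq 0$. Note that $\bA_{(\Phi_p)}$ is a localization of $\bA'$, because $\Phi_p(1)=p$. If $\Phi_p$ does not divide $f$, each graded piece becomes finite and torsion-free, hence free, over this discrete valuation ring.

\vspace{2mm}
\par $(3)$ In the Rees algebra of $\cL_\fo$, consider the subalgebra generated by $t$ and the subspaces $\Fr(F_n)t^{pn}$. Modulo $1-\zeta$, the Rees algebra is a finitely generated commutative $\mathbb{F}_p$-algebra, and the subalgebra contains all $p$-th powers. So the former is a finite module over the latter. By Nakayama's lemma, applied in each degree, the same is true over $\fo$. It remains to set $t=1$.
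\end{proof}

\subsection{The classical limit of an ideal}\label{sec_limit}

Let $J$ be a two-sided ideal of $\cS$, and let $\cJ$ be the kernel of the map $\cL\to\cN_\bK/\cN_\bK J$. It is a $U$-stable left ideal containing $\mu(\ker\epsilon)$. It is stable under right multiplication by $\cL^{inv}$, and $\cL/\cJ$ is torsion-free over $\bA$. Set
$$\cM:=(\cL/\cJ)_\bO,\qquad R:=\cM^U=\cS_\bO/(J\cap\cS_\bO).$$
Then $\cM/h=\mathbb{Q}[\cY]$ for a closed $G$-stable subscheme $\cY\subset\cR$, and $R/h=\mathbb{Q}[\cY]^G$.

\begin{definition}
The \textit{classical limit} of $J$ is the closed Poisson subscheme $\cX_J:=\operatorname{Spec}(R/h)$ of $\cX$.
\end{definition}

\section{Proof of Theorem \ref{theorem1}}

We will deduce Theorem \ref{theorem1} from the following two statements.

\begin{proposition}\label{propA}
For every two-sided ideal $J$ of $\cS$, the classical limit $\cX_J$ is either empty or equal to $\cX$.
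\end{proposition}

\begin{proposition}\label{propB}
If $\cX_J$ is empty, then $J=\cS$.
\end{proposition}

The proof has five steps. In Step $1$ we describe the Poisson subvarieties of $\cX$. In Step $2$ we compute the defect of the determinant in a first order deformation. Steps $3$ and $4$ prove Propositions \ref{propA} and \ref{propB}, and Step $5$ concludes. In the first three steps we extend scalars from $\mathbb{Q}$ to $\Qb$.

\subsection{Step $1$: The Poisson subvarieties of $\cX$}

\begin{notations}\label{not_stratum}
Let $Y\subset\cX$ be an irreducible closed subvariety and $k$ an algebraic closure of its function field. Choose $\rho\in\cR(k)$ with closed orbit, lying over the generic point of $Y$. The Zariski closure $Z$ of $\rho(\pi)$ is reductive \cite{Ric}, and so is its centralizer $H$, which is the stabilizer of $\rho$. Reductive subgroups are rigid in characteristic zero, so after conjugating $\rho$ we may assume that $Z$ and $H$ are defined over $\Qb$. Write
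$$\fz:=\operatorname{Lie}Z\subset\fg^H,\qquad\fz_0:=\fz^Z.$$
A derivation $\partial$ of $k$ defines a cocycle $\gamma\mapsto\partial\rho(\gamma)\rho(\gamma)^{-1}$ with values in $\fz$. This gives a $k$-linear map
$$\kappa:\Der(k)\to H^1(\pi,\fz)\subset H^1(\pi,\fg^H).$$
If $Y$ is a Poisson subvariety, we denote by $\Pi=\sum\Pi^{rs}\partial_r\otimes\partial_s$ its Poisson bivector, where $(\partial_r)$ is a basis of $\Der(k)$.
\end{notations}

\begin{lemma}\label{lemma_strata}
\begin{enumerate}
\item If $Y$ is a Poisson subvariety, then $\fz=\fg^H$, the map $\kappa$ is bijective, and it sends $\Pi$ to $e$ times the inverse of the restriction of $\omega$ to $H^1(\pi,\fz)$.
\item The variety $\cX$ has finitely many irreducible Poisson subvarieties.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ For a function $f$ on $\cX$ we have $\partial(f|_Y)=df(\kappa(\partial))$. So $\kappa$ is injective, whether $Y$ is Poisson or not.

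Let $I$ be the ideal of the closed orbit of $\rho$ in $k[\cR]$. The fiber of $I/I^2$ at $\rho$ is the dual of $H^1(\pi,\fg_\rho)$. Every $H$-invariant vector of this fiber extends to a $G$-invariant element of $I/I^2$, which lifts to $I^G$ because $G$ is reductive. Hence the differentials $df$ span the dual of $H^1(\pi,\fg_\rho)^H=H^1(\pi,\fg^H)$.

Equation \eqref{eq_goldman} now shows that $(\kappa\otimes\kappa)\Pi$ is $e$ times the inverse of the symplectic form of $H^1(\pi,\fg^H)$. As this bivector is non-degenerate, $\kappa$ maps onto $H^1(\pi,\fg^H)$. So a $Z$-stable complement of $\fz$ in $\fg^H$ has vanishing $H^1$. Since $g\geq 2$, computing its Euler characteristic shows that this complement is zero.

\vspace{2mm}
\par $(2)$ The number
$$d(H):=\dim H^1(\pi,\fg^H)=(2g-2)\dim\fg^H+2\dim(\fg^H\cap\operatorname{Lie}H)$$
only depends on the conjugacy class of $H$. We have shown that $\dim Y\leq d(H)$ for every $Y$, with equality when $Y$ is Poisson. So a Poisson $Y$ is an irreducible component of the closure of the Luna stratum of type $H$. There are finitely many such strata \cite{Luna}.
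\end{proof}

\subsection{Step $2$: The defect of the determinant}

Let $k_0$ be a finitely generated field extension of $\Qb$ with a Poisson bivector $\Pi=\sum\Pi^{rs}\partial_r\otimes\partial_s$. Let $E$ be a finite dimensional representation of $\pi$ over $k_0$. Choosing a basis of $E$, we get matrices $E(\gamma)$ and cocycles $c_r(\gamma):=\partial_rE(\gamma)E(\gamma)^{-1}$ with values in $\End E$. Define
$$\Omega(E):=\sum_{r,s}\Pi^{rs}\big\langle\tr(c_r\cup c_s),[\Sigma]\big\rangle\in k_0 .$$
A change of basis modifies $c_r$ by a coboundary, so $\Omega(E)$ is well defined. Using block triangular matrices, we see that $\Omega$ is additive in short exact sequences. The definition makes sense over an algebraic extension of $k_0$, and $\Omega$ is unchanged by such an extension of scalars.

\begin{lemma}\label{lemma_anomaly}
Let $P$ be a flat algebra over $\Qb[h]/(h^2)$ such that $P_0:=P/h$ is commutative and finitely generated. Let $\fp$ be a minimal prime of $P_0$, with residue field $k_0$. Let $M$ be a right $P$-module, flat over $\Qb[h]/(h^2)$, such that $M_0:=M/h$ is finitely generated. Suppose that $\mathsf{A}_i,\mathsf{B}_i$ are automorphisms of $M$ such that
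$$\prod_{i=1}^g[\mathsf{A}_i,\mathsf{B}_i]=1+ch,\qquad c\in\Qb.$$
Then the representation $E:=\bigoplus_j(M_0\fp^j/M_0\fp^{j+1})_\fp$ of $\pi$ over $k_0$ satisfies $\Omega(E)=2c\dim E$.
\end{lemma}

\begin{proof}
The commutator makes $P_0$ a Poisson algebra. Its minimal primes are Poisson ideals, so $k_0$ has a Poisson bivector. As $h$ is nilpotent, the preimage of $P_0\setminus\fp$ is an Ore set in $P$. After localizing, we may assume that $P_0$ is local Artinian. Choose a coefficient field $k_0\subset P_0$ containing $\Qb$, so that $P_0=k_0\oplus\fp$.

There is a $\Qb$-linear lift $\sigma:k_0\to P$ such that
$$\sigma(a)\sigma(b)=\sigma(ab)+\tfrac h2\{a,b\}.$$
Indeed, for an arbitrary linear lift, the difference between the two sides is $h$ times a symmetric Hochschild $2$-cocycle with values in $P_0$. This cocycle is a coboundary because $k_0$ is formally smooth over $\Qb$.

Choose a $k_0$-basis $(m_i)$ of $M_0$ adapted to the filtration $(M_0\fp^j)$, and lifts $\widetilde m_i\in M$. An automorphism $\phi$ of $M$ determines two matrices $\bar\phi$ and $\phi'$ over $k_0$ by the formula
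$$\phi(\widetilde m_j)=\sum_i\widetilde m_i\,\sigma(\bar\phi_{ij})+h\sum_i m_i\,\phi'_{ij}.$$
The matrix $\bar\phi$ is block triangular. For a second automorphism $\psi$, we find
$$(\phi\psi)(\widetilde m_j)=\sum_i\widetilde m_i\,\sigma\big((\bar\phi\bar\psi)_{ij}\big)+h\sum_im_i(\phi'\bar\psi+\bar\phi\psi')_{ij}+\frac h2\sum_{i,l}m_i\{\bar\phi_{il},\bar\psi_{lj}\}.$$
In the last sum, decompose each bracket along $P_0=k_0\oplus\fp$. The first component is the bracket of the field $k_0$. The second one pushes $m_i$ strictly deeper in the filtration, and the $m_i$ which contribute are at least as deep as $m_j$. Therefore
$$(\phi\psi)'=\phi'\bar\psi+\bar\phi\psi'+\frac12\sum_{r,s}\Pi^{rs}\,\partial_r\bar\phi\,\partial_s\bar\psi+T,$$
where $T$ is strictly block triangular. Set $\tau(\phi):=\tr(\phi'\bar\phi^{-1})$. Since $\tr(T\bar\psi^{-1}\bar\phi^{-1})=0$, we obtain
\begin{equation}\label{eq_defect}
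\tau(\phi\psi)-\tau(\phi)-\tau(\psi)=\frac12\sum_{r,s}\Pi^{rs}\tr\Big(\partial_r\bar\phi\,\bar\phi^{-1}\cdot\bar\phi\big(\partial_s\bar\psi\,\bar\psi^{-1}\big)\bar\phi^{-1}\Big).
\end{equation}
When $\bar\phi$ and $\bar\psi$ are the images of two elements of $\pi$, the right-hand side is the value on them of the $2$-cocycle $w:=\frac12\sum\Pi^{rs}\tr(c_r\cup c_s)$ of the representation $M_0$.

Now expand $\tau(\prod_i[\mathsf{A}_i,\mathsf{B}_i])$ letter by letter using \eqref{eq_defect}. The letters come in inverse pairs, and $\tau(\phi)+\tau(\phi^{-1})=-w(\bar\phi,\bar\phi^{-1})$. What remains is the value of $w$ on the standard $2$-cycle of the relator, which represents $[\Sigma]$. On the other hand $\tau(1+ch)=c\dim M_0$. Hence $2c\dim M_0=\Omega(M_0)=\Omega(E)$.
\end{proof}

\subsection{Step $3$: No ideal lives on a smaller stratum}

Let $Y$ be an irreducible Poisson subvariety of $\cX$, and keep Notations \ref{not_stratum}. Let $\fm$ be the orthogonal of $\fz$ in $\fg$. For $\mathfrak{a}\in\{\fz_0,\fz,\fm\}$, define $C_{\mathfrak{a}}:=\sum_j\ad(x_j)\ad(x^j)\in\End\fg$, where $(x_j)$ and $(x^j)$ are dual bases of $\mathfrak{a}$ for $\beta$. Since $\beta$ is the Killing form, $C_\fz+C_\fm=1$. For an irreducible $Z$-submodule $E\subset\fg$, set
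$$\Delta(E):=(2g-2)\tr_E C_\fm-2\tr_E C_{\fz_0}.$$

\begin{lemma}\label{lemma_casimir}
Let $E\subset\fg$ be an irreducible $Z$-submodule, seen as a representation of $\pi$ over $k$.
\begin{enumerate}
\item There is a constant $e'\neq 0$, independent of $Y$ and $E$, such that
$$\Omega(E)=e'\big((2g-2)\dim E-\Delta(E)\big).$$
\item One has $\Delta(E)\geq 0$.
\item If $E\subset\fz$ and $\Delta(E)=0$, then $[\fm,E]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ We may take $E$ defined over $\Qb$. The class of $c_r$ is then the image of $\kappa(\partial_r)$ under $\fz\to\End E$. Write $\tr_E(xy)=\beta(Qx,y)$ for $x,y\in\fz$, where $Q$ is a $Z$-equivariant endomorphism of $\fz$. By Lemma \ref{lemma_strata}, $\Omega(E)$ is the contraction of $\omega(Q\,\cdot,\cdot)$ with $e\,\omega^{-1}$. This is $e'$ times the trace of $Q$ on $H^1(\pi,\fz)$, where $e'=\pm e$.

The alternating sum of the traces of $Q$ on the cohomology groups of $\fz$ is $(2-2g)\tr_\fz Q$, and both $H^0$ and $H^2$ are isomorphic to $\fz_0$. So the trace on $H^1$ is
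$$(2g-2)\tr_\fz Q+2\tr_{\fz_0}Q=(2g-2)\tr_EC_\fz+2\tr_EC_{\fz_0},$$
which gives the formula.

\vspace{2mm}
\par $(2)$ Work over $\mathbb{C}$ and choose a compact form of $G$ containing a compact form of $Z$. The conjugation $x\mapsto\bar x$ preserves $\fz_0$, $\fz$ and $\fm$, and $\langle x,y\rangle:=-\beta(x,\bar y)$ is a Hermitian product on $\fg$. For any orthonormal basis $(x_j)$ of $\mathfrak{a}$, we have
\begin{equation}\label{eq_HS}
\langle C_{\mathfrak{a}}x,x\rangle=\sum_j\|[x_j,x]\|^2.
\end{equation}
By Schur's lemma, $\fz_0$ acts on $E$ through a character $\alpha$. If $\alpha=0$, then $\Delta(E)=(2g-2)\tr_EC_\fm\geq0$.

Suppose that $\alpha\neq 0$. Since $\fz_0$ acts trivially on $\fz$, we have $E\subset\fm$. Let $x\in E$ be a unit vector, so that $\bar x$ is a unit vector of $\fm$. Let $(y_j)$ be a real orthonormal basis of $\fz_0$. The invariance of $\beta$ gives $\langle[x,\bar x],y_j\rangle=\alpha(y_j)$. Hence
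$$\langle C_\fm x,x\rangle\geq\|[\bar x,x]\|^2\geq\sum_j|\alpha(y_j)|^2=\langle C_{\fz_0}x,x\rangle.$$
As $2g-2\geq 2$, we conclude that $\Delta(E)\geq 0$.

\vspace{2mm}
\par $(3)$ Here $\alpha=0$, so the assertion follows from \eqref{eq_HS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
Suppose that $\cX_J$ is not empty, and use the notations of Section \ref{sec_limit}. Let $\fp$ be a minimal prime of $R/h$ and $Y$ the corresponding component of $\cX_J$. It is a Poisson subvariety, to which we apply Notations \ref{not_stratum}. The closed orbit of $\rho$ is contained in $\cY$.

For an irreducible module $V$, the right $R$-module $(V\otimes\cM)^U$ is flat over $\bO$. Its reduction $M_0=(V\otimes\Qb[\cY])^G$ is finitely generated over $R/h=\Qb[\cY]^G$. By (P4), it carries automorphisms satisfying \eqref{eq_euler}. The right-hand side of that equation is $1+c_Vh$ modulo $h^2$, where $c_V$ does not depend on $J$, and $c_V\neq 0$ if $V$ is non-trivial. Let $E_V$ be the representation of Lemma \ref{lemma_anomaly}, with scalars extended to $k$. Then
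\begin{equation}\label{eq_main}
\Omega(E_V)=2c_V\dim E_V.
\end{equation}

We need two properties of $E_V$. First, \textit{$V^H$ is a quotient of $E_V$}. Indeed, restriction to the closed orbit of $\rho$ maps $M_0\otimes_{R/h}k$ onto $(V\otimes k[G/H])^G=V^H$, and this map commutes with $\pi$.

Second, \textit{every composition factor of $E_V$ is a summand of the semisimple representation $V_\rho$}. To see this, let $a\in(R/h)[\pi]$. The characteristic polynomial of $a$ on $V$, at a variable point of $\cY$, has $G$-invariant coefficients. By the Cayley-Hamilton theorem it annihilates the action of $a$ on $M_0$. This identity is polynomial in the coefficients of $a$. So every $a\in k[\pi]$, acting on $E_V$, is annihilated by its characteristic polynomial on $V_\rho$. The kernel of $k[\pi]\to\End V_\rho$ thus acts on $E_V$ as a nil ideal, and it kills the composition factors.

\vspace{2mm}
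\par We now compute $c_\fg$ from the case $J=0$, where $Y=\cX$ by Lemma \ref{lemma_flat}. There are representations of $\pi$ with Zariski dense image, so the generic stabilizer $H$ is the center of $G$. Hence $\fz=\fg$ and $\Delta(\fg)=0$. The representation $E_\fg$ is not zero and all its composition factors are equal to $\fg$. Equation \eqref{eq_main} and Lemma \ref{lemma_casimir} give $2c_\fg=e'(2g-2)$.

Returning to an arbitrary $J$, Equation \eqref{eq_main} for $V=\fg$ becomes
$$\sum_E\Delta(E)=0,$$
where $E$ runs over the composition factors of $E_\fg$. By Lemma \ref{lemma_casimir}, each term vanishes. The irreducible summands of $\fz=\fg^H$ occur in this sum, so $[\fm,\fz]=0$. Therefore $\fz$ is an ideal of the simple Lie algebra $\fg$.

If $\fz=\fg$, then $\dim Y=\dim H^1(\pi,\fg_\rho)\geq\dim\cX$. Since $\cX$ is integral, $\cX_J=\cX$.

\vspace{2mm}
\par It remains to exclude the case $\fz=0$. Then $Y$ is a point and $\Omega=0$. By \eqref{eq_main}, $E_V=0$ for every non-trivial irreducible $V$. In particular $V^H=0$ for all such $V$. So the affine variety $G/H$ has only constant functions, $H=G$, and $\rho$ is central.

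Let $I\subset\Qb[G^{2g}]$ be the ideal of $\cY$. It is the reduction of the left ideal $\cJ$, and $\cL/\cJ$ is torsion-free, so $\{I,I\}\subset I$. Consider the functions
$$\rho'\mapsto\tr\big(\ad(\xi)\operatorname{Ad}\rho'(\gamma)\big),\qquad\xi\in\fg,\quad\gamma\in\{a_1,b_1,\ldots,a_g,b_g\}.$$
They span copies of the adjoint representation, they vanish at $\rho$, and their differentials span the cotangent space of $G^{2g}$ at $\rho$. By (P2), two of them, say $x$ and $y$, satisfy $\{x,y\}(\rho)\neq 0$. Since $E_\fg=0$, there is an invariant function $f$ with $f(\rho)\neq 0$ and $fx,fy\in I$. Then $\{fx,fy\}$ belongs to $I$, whereas its value at $\rho\in\cY$ is $f(\rho)^2\{x,y\}(\rho)\neq 0$. This is a contradiction.
\end{proof}

\subsection{Step $4$: No ideal lives at infinity}

\begin{proof}[Proof of Proposition \ref{propB}]
Suppose that $J\neq\cS$ and that $\cX_J$ is empty. Then $\cL/\cJ\neq 0$ and $\cM=h\cM$. Clearing denominators, we find
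$$u\in\cJ\quad\mbox{ such that }\quad u\equiv N\pmod{h\cL},$$
for some non-zero integer $N$.

Let $Y_1,\ldots,Y_n$ be the irreducible Poisson subvarieties of $\cX$ over $\Qb$ (Lemma \ref{lemma_strata}). For each $j$, choose $\rho_j\in\cR(\Qb)$ with closed orbit, lying over a point of $Y_j$. Choose a prime $p$ which does not divide $6DN$, which satisfies the conclusion of Lemma \ref{lemma_noeth} $(2)$ for $\cJ$, and such that all the $\rho_j$ are integral at the places above $p$.

We use the notations of (P5). Let $\cJ_\zeta$ be the left ideal of $\cL_{\mathbb{Q}(\zeta)}$ obtained by specializing $\cJ$. It is proper, because $(\cL/\cJ)_{(\Phi_p)}$ is free and not zero. Identifying $\cZ\otimes\mathbb{Q}$ with $\mathbb{Q}(\zeta)[G^{2g}]$, we get a proper ideal
$$\mathfrak{b}:=\cJ_\zeta\cap\mathbb{Q}(\zeta)[G^{2g}].$$
It is $G$-stable by (P5)(a). It contains the ideal of $\cR$ by (P5)(b), since $\mu(\ker\epsilon)\subset\cJ$.

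\vspace{2mm}
\par We claim that $\mathfrak{b}^G$ is a Poisson ideal. Let $z\in\mathbb{Q}(\zeta)[G^{2g}]^G$. By (P1), it lifts to an invariant element $\tilde z\in\cL_{(\Phi_p)}$. Since $z$ is central, $\delta:=[\tilde z,\cdot]/\Phi_p$ is a derivation of $\cL_{(\Phi_p)}$. The ideal $\cJ_{(\Phi_p)}$ is stable under multiplication by $\tilde z$ on both sides, and $\cL/\cJ$ is torsion-free. So $\delta$ preserves $\cJ_{(\Phi_p)}$, and its specialization preserves $\cJ_\zeta$. By (P5)(c), this specialization acts on $\mathbb{Q}(\zeta)[G^{2g}]$ as a non-zero multiple of $\{z,\cdot\}$. The claim follows.

The zero set of $\mathfrak{b}^G$ is therefore a non-empty closed Poisson subvariety of $\cX$, and it contains some $Y_j$. It is the image of the zero set of $\mathfrak{b}$, which is closed and $G$-stable. Hence every element of $\mathfrak{b}$ vanishes at $\rho_j$.

\vspace{2mm}
\par On the other hand, $\cL_\fo/\cL_\fo u$ is a finitely generated $\cZ$-module by Lemma \ref{lemma_noeth} $(3)$. It vanishes modulo $1-\zeta$, because $u$ is congruent to $N$, which is a unit of $\fo$. By Nakayama's lemma, it is killed by some $z\in1+(1-\zeta)\cZ$. Then $z\in\cL_\fo u$, so $z\in\mathfrak{b}$. But $\rho_j$ is integral above $p$, so $z(\rho_j)$ is congruent to $1$ at a place above $p$, and it is not zero. This contradiction concludes the proof.
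\end{proof}

\subsection{Step $5$: Conclusion}

\begin{lemma}\label{lemma_separated}
One has $\bigcap_nh^n\cS_\bO=0$.
\end{lemma}

\begin{proof}
Call this intersection $I$. It is a two-sided ideal of $\cS_\bO$ on which $h$ is invertible, so it is an ideal of $\cS$. By Lemma \ref{lemma_noeth} $(1)$, it has generators $x_1,\ldots,x_r$ as a left $\cS_\bO$-module. Write $x:=(x_1,\ldots,x_r)\in I^r$. The increasing sequence of right submodules $h^{-n}x\cS_\bO$ of $I^r$ is stationary. So $x=hxs$ for some $s\in\cS_\bO$, and $I(1-hs)=0$.

The right annihilator of $I$ in $\cS$ is a two-sided ideal. It contains $1-hs$, so its classical limit is empty. By Proposition \ref{propB} it equals $\cS$, that is $I=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
Let $J$ be a proper two-sided ideal. By Propositions \ref{propA} and \ref{propB}, $\cX_J=\cX$. This means that $J\cap\cS_\bO\subset h\cS_\bO$. As $J$ is a $\bK$-vector space, we get $J\cap\cS_\bO=h(J\cap\cS_\bO)$, so $J=0$ by Lemma \ref{lemma_separated}. Hence $\cS$ is simple.

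\vspace{2mm}
\par To compute the center, embed $\Sigma\times[0,1]$ in $S^3$. The Reshetikhin-Turaev invariant gives a $\bK$-linear form $\mathrm{ev}$ on $\cS$ such that $\mathrm{ev}(1)=1$ and $\mathrm{ev}(\cS_\bO)\subset\bO$. If the center is larger than $\bK$, it contains some $z\neq 0$ with $\mathrm{ev}(z)=0$. By Lemma \ref{lemma_separated}, we can rescale $z$ so that $z\in\cS_\bO\setminus h\cS_\bO$. Its reduction is a non-zero Poisson central function on $\cX$. Since $\cX$ is geometrically integral and generically symplectic, this function is a non-zero constant. This constant is congruent to $\mathrm{ev}(z)$ modulo $h$, a contradiction.

\vspace{2mm}
\par So $\cS$ is central simple over $\bK$, and therefore $\cS\otimes\bK'$ is central simple over $\bK'$ for every extension $\bK'$. To prove that it is a domain, we may assume that $\bK'$ is finitely generated over $\bK$. Choose a discrete valuation ring $\bO'$ dominating $\bO$, with fraction field $\bK'$ and uniformizer $\varpi$. By Lemma \ref{lemma_flat}, the algebra $\cS':=\cS_\bO\otimes_\bO\bO'$ is torsion-free and $\cS'/\varpi$ is a domain. The intersection $\bigcap_n\varpi^n\cS'$ is a proper ideal of $\cS\otimes\bK'$, so it is zero. Thus each non-zero element of $\cS\otimes\bK'$ is a power of $\varpi$ times an element of $\cS'$ with non-zero reduction. The product of two such elements is not zero.
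\end{proof}

\section{Representations of skein algebras}

\subsection{Faithfulness}

\begin{proof}[Proof of Corollary \ref{coro1}]
The annihilator of a non-zero module is a proper two-sided ideal, so it is zero. The algebra $\cS$ is infinite dimensional by Lemma \ref{lemma_flat}, so a faithful module is infinite dimensional. For a handlebody, evaluation in $S^3$ shows that the empty skein is not zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro2}]
An element of $\cS$ is represented by ribbon graphs involving finitely many colours and finitely many coefficients in $\bK$. For $\ell$ large, they can be specialized at the root of unity of level $\ell$, and they define an operator on $V_\ell$. Two representatives differ by finitely many local relations, so they give the same operator for $\ell$ large. Fix an infinite set of levels. The elements acting by zero at all but finitely many of these levels form a proper two-sided ideal, which is zero by Theorem \ref{theorem1}. This proves the first assertion.

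A non-central mapping class $\phi$ changes the length of some closed curve for some hyperbolic metric. Lift the holonomy of this metric to $\SL_2$ and compose with a principal morphism $\SL_2\to G$. The adjoint trace of a curve is then an increasing function of its length, so $\phi$ acts non-trivially on $\cX$. Hence $\phi(x)\neq x$ for some $x\in\cS$. By the first assertion, for $\ell$ large the operator of $\phi$ on $V_\ell$ does not commute with that of $x$, so it is not a scalar.
\end{proof}

\subsection{Comparison with previous works}\label{sec_comparison}

For $G=\SL_2$, Przytycki and Sikora \cite{PS} proved that skein algebras are domains and computed their centers, and L\^e \cite{Le} proved that the action on the skein module of a handlebody is faithful. These proofs rely on the basis of multicurves, whereas ours uses no basis. For the torus and $G=\SL_N$, Gunningham, Jordan and Vazirani \cite{GJV} identified the skein algebra with the Weyl group invariants of a quantum torus, which form a simple algebra. We do not know of any published simplicity result in higher rank and genus at least two. The second assertion of Corollary \ref{coro2} is due to Andersen \cite{And} for $\SL_N$, and to Freedman, Walker and Wang \cite{FWW} for $\SL_2$. On the additive side, Van den Bergh \cite{VdB} proved cases of the Levasseur-Stafford conjecture for $\SL_2$.

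\vspace{2mm}
\par Several ingredients of the proof have precedents. Taking determinants in a topological relation is the idea behind the theorem of Vafa \cite{Vafa} and Anderson-Moore on the rationality of twists. Its additive version is the trace obstruction for deformed preprojective algebras \cite{CBH}. The use of a coefficient field and of a triangular basis in Lemma \ref{lemma_anomaly} is modelled on Gabber's proof of the involutivity theorem \cite{Gab}. Lemma \ref{lemma_strata} is a form of the well-known description of the symplectic leaves of a Hamiltonian reduction. The derivations $\delta$ of Step $4$ are those of the theory of Poisson orders \cite{BG, GaJS}, and the passage from $\zeta$ to $1$ modulo $p$ is familiar from Habiro's work \cite{Hab}. Our contribution is the constraint \eqref{eq_main} on an arbitrary quotient, its combination with Lemma \ref{lemma_casimir}, and Proposition \ref{propB}.

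\section{Concluding remarks}

We end with some comments on the scope of Theorem \ref{theorem1}.

\vspace{2mm}
\par $(1)$ In the language of lattice gauge field theory, the theorem says that the flatness constraint cuts out a maximal ideal of the algebra $\cL^{inv}_\bK$ of observables. So the algebra of the closed surface is the image of $\cL^{inv}_\bK$ in any non-zero representation where this ideal acts by zero, for instance in the space of spin networks of a handlebody.

\vspace{2mm}
\par $(2)$ The hypothesis $g\geq 2$ is used in an essential way, and we say nothing about the torus. In genus two the inequality of Lemma \ref{lemma_casimir} is sharp: for $G=\SL_2$ and $Z$ a maximal torus, $\Delta$ vanishes on both root spaces.

\vspace{2mm}
\par $(3)$ The proof needs $q$ to be transcendental, since it specializes one ideal both at $1$ and at a root of unity. We do not know whether the skein algebra is simple, for every $G$, when $q$ is an algebraic number which is not a root of unity. At the roots of unity of (P5), the Frobenius center produces many ideals.

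\vspace{2mm}
\par $(4)$ We have not treated the additive problem. It would be interesting to find, for an arbitrary representation of a reductive group, a relation that could replace \eqref{eq_euler} in the Levasseur-Stafford conjecture.

\begin{thebibliography}{GaJS}

\bibitem[AGS]{AGS} A.~Yu. Alekseev, H.~Grosse and V.~Schomerus, \emph{Combinatorial quantization of the Hamiltonian Chern-Simons theory I, II}, Comm. Math. Phys. \textbf{172} (1995) and \textbf{174} (1996).

\bibitem[And]{And} J.~E. Andersen, \emph{Asymptotic faithfulness of the quantum $SU(n)$ representations of the mapping class groups}, Ann. of Math. \textbf{163} (2006).

\bibitem[BFR]{BFR} S.~Baseilhac, M.~Faitg and P.~Roche, \emph{Noetherian and affine properties of quantum moduli and $\mathfrak{g}$-skein algebras}, arXiv:2302.00396.

\bibitem[BBJ1]{BBJ1} D.~Ben-Zvi, A.~Brochier and D.~Jordan, \emph{Integrating quantum groups over surfaces}, J. Topol. \textbf{11} (2018).

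\bibitem[BBJ2]{BBJ2} D.~Ben-Zvi, A.~Brochier and D.~Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. \textbf{24} (2018).

\bibitem[BG]{BG} K.~A. Brown and I.~Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. \textbf{559} (2003).

\bibitem[BR]{BR} E.~Buffenoir and Ph.~Roche, \emph{Two dimensional lattice gauge theory based on a quantum group}, Comm. Math. Phys. \textbf{170} (1995).

\bibitem[Coo]{Coo} J.~Cooke, \emph{Excision of skein categories and factorisation homology}, Adv. Math. \textbf{414} (2023).

\bibitem[CBH]{CBH} W.~Crawley-Boevey and M.~P. Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. \textbf{92} (1998).

\bibitem[DCL]{DCL} C.~De~Concini and V.~Lyubashenko, \emph{Quantum function algebra at roots of $1$}, Adv. Math. \textbf{108} (1994).

\bibitem[FR]{FR} V.~V. Fock and A.~A. Rosly, \emph{Poisson structure on moduli of flat connections on Riemann surfaces and the $r$-matrix}, Amer. Math. Soc. Transl. Ser. 2 \textbf{191} (1999).

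\bibitem[FWW]{FWW} M.~H. Freedman, K.~Walker and Z.~Wang, \emph{Quantum $SU(2)$ faithfully detects mapping class groups modulo center}, Geom. Topol. \textbf{6} (2002).

\bibitem[Gab]{Gab} O.~Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. \textbf{103} (1981).

\bibitem[GaJS]{GaJS} I.~Ganev, D.~Jordan and P.~Safronov, \emph{The quantum Frobenius for character varieties and multiplicative quiver varieties}, arXiv:1901.11450.

\bibitem[Gol]{Gol} W.~M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. \textbf{85} (1986).

\bibitem[GuJS]{GuJS} S.~Gunningham, D.~Jordan and P.~Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. \textbf{232} (2023).

\bibitem[GJV]{GJV} S.~Gunningham, D.~Jordan and M.~Vazirani, \emph{Quantum character theory}, arXiv:2309.03117.

\bibitem[Hab]{Hab} K.~Habiro, \emph{Cyclotomic completions of polynomial rings}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004).

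\bibitem[Jan]{Jan} J.~C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[Kor]{Kor} J.~Korinman, \emph{Finite presentations for stated skein algebras and lattice gauge field theory}, arXiv:2012.03237.

\bibitem[L\^e]{Le} T.~T.~Q. L\^e, \emph{Faithfullness of geometric action of skein algebras}, preprint, 2021.

\bibitem[LS]{LS} T.~Levasseur and J.~T. Stafford, \emph{Rings of differential operators on classical rings of invariants}, Mem. Amer. Math. Soc. \textbf{81} (1989), no. 412.

\bibitem[Li]{Li} J.~Li, \emph{The space of surface group representations}, Manuscripta Math. \textbf{78} (1993).

\bibitem[Lun]{Luna} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).

\bibitem[Lu90]{Lus90} G.~Lusztig, \emph{Quantum groups at roots of $1$}, Geom. Dedicata \textbf{35} (1990).

\bibitem[Lu93]{Lus93} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

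\bibitem[Par]{Par} J.~Paradowski, \emph{Filtrations of modules over the quantum algebra}, Proc. Sympos. Pure Math. \textbf{56}, Part 2 (1994).

\bibitem[PS]{PS} J.~H. Przytycki and A.~S. Sikora, \emph{Skein algebras of surfaces}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem[Ric]{Ric} R.~W. Richardson, \emph{Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. \textbf{57} (1988).

\bibitem[Vaf]{Vafa} C.~Vafa, \emph{Toward classification of conformal theories}, Phys. Lett. B \textbf{206} (1988).

\bibitem[VdB]{VdB} M.~Van~den~Bergh, \emph{Some rings of differential operators for $\mathrm{Sl}_2$-invariants are simple}, J. Pure Appl. Algebra \textbf{107} (1996).

\end{thebibliography}

\end{document}
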